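\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Rr}{Re}
\DeclareMathOperator{\Ii}{Im}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rq}[Th]{Remark}
\newtheorem*{ThA}{Theorem \ref{th:ex}$'$}
\newtheorem*{ThB}{Theorem \ref{th:uni}$'$}
\numberwithin{equation}{section}

\begin{document}

\title[Multi-vortices of the abelian Higgs model]{On existence, smoothness and uniqueness of multi-vortices of the abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the abelian Higgs model in $\RR^{1+2}$ with an arbitrary coupling constant. Given finitely many vortices of any degrees, and distinct velocities below the speed of light, we construct a smooth solution which converges exponentially to the superposition of the boosted vortices. We also classify, up to gauge, the solutions which converge in $H^1\times L^2$ as fast as a fixed power of $1/t$. There is exactly one if the vortices are stable. In general they form a family with as many parameters as the sum of the Morse indices.
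\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalities on the abelian Higgs model}

The abelian Higgs model couples a complex field $\phi$ and a real one-form $A=A_\mu dx^\mu$ on $\RR^{1+2}$ through the equations
\begin{equation}\label{AH}\tag{AH}
D^\mu D_\mu\phi=\frac\lambda2(|\phi|^2-1)\phi,\qquad
\partial^\mu F_{\mu\nu}=-\Ii(\bar\phi D_\nu\phi).
\end{equation}
Here $\lambda>0$, $D_\mu=\partial_\mu-iA_\mu$ and $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu$. We write $x^0=t$, raise indices with $\mathrm{diag}(-1,1,1)$, and set $\Box=\partial^\mu\partial_\mu$.

This system is the relativistic version of the Ginzburg--Landau theory of superconductivity, and the simplest gauge theory with topological solitons \cite{NO,JT}. Its Cauchy problem is globally solvable \cite{BM}. It is invariant under the Poincar\'e group and under the gauge transformations
\[(\phi,A)\mapsto(e^{i\chi}\phi,A+d\chi),\qquad \chi\in H^1_{loc}\ \text{real-valued}.\]

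The static solutions we are interested in are the critical points $(q,b)$, with $q:\RR^2\to\CC$ and $b=b_1dy^1+b_2dy^2$, of
\[\mathcal E(q,b)=\frac12\int_{\RR^2}\Big(\sum_{i=1,2}|(\partial_i-ib_i)q|^2+|\operatorname{curl}b|^2+\frac\lambda4(1-|q|^2)^2\Big)dy.\]
We call \emph{vortex} a critical point which is smooth, bounded with all its derivatives, and such that for some $c>0$ and every multi-index $\beta$,
\begin{equation}\label{decay}
|\partial^\beta(1-|q|^2)|+|\partial^\beta(\partial_i-ib_i)q|+|\partial^\beta\operatorname{curl}b|\le C_\beta e^{-c|y|}.
\end{equation}
Every smooth critical point of finite energy is a vortex in a suitable gauge. Indeed, \eqref{decay} for $\beta=0$ is proved in \cite[Chapter III]{JT}, and elliptic regularity gives the rest in a gauge where $q/|q|=e^{in\vartheta}$ outside a disc ($\vartheta$ is the polar angle). The integer $n$ is the \emph{degree}. The \emph{Morse index} is the maximal dimension of a subspace of $H^1(\RR^2,\CC\times\RR^2)$ on which the Hessian $\mathcal E''(q,b)$ is negative definite.

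For every $\lambda>0$ and $n\ne0$ there is a symmetric vortex $q=\rho(|y|)e^{in\vartheta}$, where $\rho$ vanishes only at the origin, to order $|n|$ \cite{Pl,BC}. Gustafson and Sigal \cite{GS1} proved that its Morse index is zero if $|n|=1$ or $\lambda<1$, and positive if $|n|\ge2$ and $\lambda>1$. For $\lambda=1$, Taubes \cite{Ta} constructed a vortex with any prescribed finite set of zeros and multiplicities. These vortices minimize $\mathcal E$ in their degree class, so they have index zero.

\medskip
Fix $K$ vortices $(q_k,b_k)$, points $x_k\in\RR^2$, and velocities $v_k\in\RR^2$ such that
\[|v_k|<1,\qquad v_k\ne v_l\ \text{ for } k\ne l.\]
Let $\gamma_k=(1-|v_k|^2)^{-1/2}$, and let $\Gamma_k$ be the dilation of $\RR^2$ by the factor $\gamma_k$ in the direction $v_k$. The rest frame of the $k$-th vortex has coordinates
\begin{equation}\label{frame}
y_k=\Gamma_k(x-x_k-v_kt),\qquad
\tau_k=\gamma_k\big(t-v_k\cdot(x-x_k)\big)=\frac t{\gamma_k}-v_k\cdot y_k,
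\end{equation}
and $\phi_k=q_k(y_k)$, $A_k=b_{k,i}(y_k)\,dy_k^i$ is a solution of \eqref{AH}. The superposition of these solutions is
\[\Phi=\prod_{k=1}^K\phi_k,\qquad \cA=\sum_{k=1}^KA_k.\]
For a function $w(t,x)$ and an integer $s$, we set
\[\|w(t)\|_s=\|w(t)\|_{H^s}+\|\partial_tw(t)\|_{H^{s-1}},\qquad
X^s(T)=C([T,\infty),H^s)\cap C^1([T,\infty),H^{s-1}).\]
A \emph{multi-vortex} is a solution of \eqref{AH} such that $(\phi-\Phi,A-\cA)$ belongs to $X^1(T)$ for some $T$ and
\begin{equation}\label{def:multi}
\lim_{t\to+\infty}\|(\phi-\Phi,A-\cA)(t)\|_1=0.
\end{equation}
No gauge condition is part of this definition.

The known results on the motion of several vortices concern small velocities and finite times. Stuart \cite{St} justified Manton's geodesic approximation \cite{Man} for $\lambda$ close to $1$, velocities of order $\varepsilon$ and times of order $1/\varepsilon$. Gustafson and Sigal \cite{GS2} derived effective equations for distant, slow, stable vortices, on long but bounded time intervals. For a single vortex of degree one, asymptotic stability has recently been studied in \cite{LPPSS}. We know of no solution of \eqref{AH} which has been shown to behave like several vortices in relative motion as $t\to+\infty$.

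Much more is known for equations without gauge symmetry, starting from the works of Merle \cite{Me} and Martel \cite{Ma}. For scalar Klein--Gordon equations, multi-solitons were constructed by C\^ote and Mu\~noz \cite{CMu} and by C\^ote and Martel \cite{CMa}, and classification results are due to Friederich \cite{Fr} and to Chen and Jendrej \cite{CJ}; see also \cite{MM} for the energy-critical wave equation. For Schr\"odinger equations, C\^ote and Friederich \cite{CF} obtained smooth multi-solitons, and proved uniqueness among solutions converging like a large power of $1/t$. Their method is our starting point for the two questions studied here: do multi-vortices exist, and how many are there?

\subsection{Main results}

We begin with vortices and antivortices of unit degree. In the next two statements, $\lambda>0$ is arbitrary and each $(q_k,b_k)$ is the symmetric vortex of degree $+1$ or $-1$.

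\begin{Th}[Existence of smooth multi-vortices]\label{th:ex}
There exist $\theta>0$, $T>0$ and a smooth solution $(\phi,A)$ of \eqref{AH} on $[T,\infty)\times\RR^2$ such that for every $s\ge1$,
\begin{equation}\label{conv}
\forall\,t\ge T,\qquad \|(\phi-\Phi,A-\cA)(t)\|_s\le C_se^{-\theta t}.
\end{equation}
\end{Th}

\begin{Th}[Conditional uniqueness]\label{th:uni}
There exists $N$ such that every multi-vortex satisfying
\begin{equation}\label{class}
\|(\phi-\Phi,A-\cA)(t)\|_1=O(t^{-N})\qquad\text{as }t\to+\infty
\end{equation}
is gauge equivalent, for large $t$, to the solution of Theorem \ref{th:ex}.
\end{Th}

\begin{Rq}
Since \eqref{conv} gives convergence in $C^1$, the field $\phi(t)$ has exactly $K$ zeros for large $t$, located at $x_k+v_kt+O(e^{-\theta t})$.

The integer $N$ depends on $\lambda$ and on the parameters of the vortices. We do not prove uniqueness under the sole assumption \eqref{def:multi}.
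\end{Rq}

\subsection{General vortices}

The proofs require no symmetry, stability or non-degeneracy. From now on the $(q_k,b_k)$ are arbitrary vortices. Their Morse indices $m_k$ are finite (Lemma \ref{lem:spec}), and we set $m=m_1+\dots+m_K$.

\begin{ThA}
The conclusion of Theorem \ref{th:ex} holds for every $\lambda>0$ and arbitrary vortices.
\end{ThA}

\begin{ThB}
There exist $N$ and a family $(\phi^p,A^p)_{p\in\RR^m}$ of smooth solutions of \eqref{AH}, each satisfying \eqref{conv} on some interval $[T(p),\infty)$, with the following property. Every multi-vortex satisfying \eqref{class} is gauge equivalent, for large $t$, to exactly one member of the family.
\end{ThB}

The parameters are the amplitudes of the exponentially decaying modes of the vortices; see \eqref{param}. Theorem \ref{th:uni} follows because $m=0$ in that case, by \cite{GS1}. The same reference shows that uniqueness holds for symmetric vortices of any degrees when $\lambda<1$, and that it fails when $\lambda>1$ and one of them has degree $|n|\ge2$. At the critical coupling, the velocities may coincide.

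\begin{Cor}
Let $\lambda=1$, and let $(\xi_i,u_i)\in\RR^2\times\RR^2$, $1\le i\le n$, be any pairs with $|u_i|<1$. There is a superposition of Taubes vortices whose zeros are the points $\xi_i+u_it$, and the conclusions of Theorems \ref{th:ex} and \ref{th:uni} hold for it.
\end{Cor}

Indeed, take for the $v_k$ the distinct values of the $u_i$, set $x_k=0$, and let $q_k$ vanish at the points $\Gamma_k\xi_i$ with $u_i=v_k$. Then $m=0$.

\subsection{Outline of the paper and the proofs}

\subsubsection{The main content}

We use two ideas of \cite{CF}. The first concerns a Weinstein functional localized by cut-offs in $x/t$, as in \cite{MMT}. Its derivative is only $O(t^{-1}\|w\|^2)$, but this is enough to force $w=0$ when $w=O(t^{-N})$ with $N$ large. The second, which goes back to \cite{Ma}, is to correct the $H^s$ norm so that its derivative contains no quadratic term of top order. The regularity can then be raised one derivative at a time.

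Gauge invariance creates three obstacles. The Hessian has an infinite-dimensional kernel. The superposition violates the Gauss constraint, so it cannot serve as Cauchy data at a large time. Finally, the temporal and Coulomb gauges single out one frame whereas the problem has $K$ of them, and in a covariant gauge the natural quadratic energy is indefinite.

In Section 2 we use the covariant background gauge of 't~Hooft \cite{tH}, whose static form appears in \cite{St,GS1}, and we drop the gauge condition at first. In the rest frame of a vortex, the time component of the potential decouples from the linearized system, so the sign of its energy can be reversed. This gives a different scalar product near each vortex. Gluing them costs $O(1/t)$, which is the loss that the first idea tolerates. After solving the reduced system, we recover the gauge condition from a wave equation, as in \cite{FB}. No Cauchy data are available for that equation, and it is again the uniqueness argument of \cite{CF} which shows that its solution vanishes.

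In Section 3 we put an arbitrary solution satisfying \eqref{class} in the background gauge, and show that it converges exponentially. We then identify its parameters one decay rate after another, following the scheme of Combet \cite{Co}. The Appendix contains the spectral facts about one vortex.

\subsubsection{Some notations}

The unknown $w=(\psi,a)$ takes values in the real vector space $\CC\times\RR^3$. We write
\[w^*(t)=\sup_{r\ge t}\|w(r)\|_1.\]
The constants $c,C>0$ may change from line to line, and do not depend on $t$ or on the initial time $T\ge1$. The rate $\theta>0$ is fixed so small that \eqref{error}, \eqref{compare}, \eqref{local} and \eqref{modes} hold, and that the exponents $e_j$ defined in \S\ref{ss:one} satisfy $e_j\ge3\theta$. Energy identities are written for smooth functions; they extend to $X^s$ by approximating the Cauchy data and the source.

\section{Existence of smooth multi-vortices of \eqref{AH}}

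\subsection{\underline{Step 1}: Reduction to a semilinear wave system}

For any smooth pair $(\phi,A)$, the quantities
\[E_\phi=-D^\mu D_\mu\phi+\frac\lambda2(|\phi|^2-1)\phi,\qquad
E_\nu=-\partial^\mu F_{\mu\nu}-\Ii(\bar\phi D_\nu\phi)\]
satisfy
\begin{equation}\label{noether}
\partial^\nu E_\nu=\Ii(\bar\phi E_\phi).
\end{equation}
Let $R=(R_\phi,R_\nu)$ be their value at $(\Phi,\cA)$. Writing $D\phi_k=(\partial-iA_k)\phi_k$, the Leibniz rule gives
\begin{align*}
R_\phi&=\frac\lambda2\Big(|\Phi|^2-1-\sum_k(|\phi_k|^2-1)\Big)\Phi-\sum_{k\ne l}D^\mu\phi_kD_\mu\phi_l\prod_{i\ne k,l}\phi_i,\\
R_\nu&=\sum_k\Ii(\bar\phi_kD_\nu\phi_k)\Big(1-\prod_{l\ne k}|\phi_l|^2\Big).
\end{align*}
After expanding in the quantities $|\phi_k|^2-1$, every term contains two factors which, by \eqref{decay}, decay exponentially away from two different vortices. Hence
\begin{equation}\label{error}
\|R(t)\|_{H^s}\le C_se^{-3\theta t}\qquad\text{for all }s.
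\end{equation}

Write $\phi=\Phi+\psi$, $A=\cA+a$ and $w=(\psi,a)$. Let $\nabla_\mu$ act as $\partial_\mu-i\cA_\mu$ on complex fields and as $\partial_\mu$ on $a$. The \emph{background gauge} is the condition $G=0$, where
\[G=\partial^\mu a_\mu-\Ii(\bar\Phi\psi).\]
We consider the \emph{reduced system}
\begin{equation}\label{red0}
E_\phi=iG\phi,\qquad E_\nu=\partial_\nu G.
\end{equation}
Since $D^\mu D_\mu\phi=\nabla^\mu\nabla_\mu\phi-2ia^\mu\nabla_\mu\phi-i(\partial^\mu a_\mu)\phi-a^\mu a_\mu\phi$, it takes the form
\begin{equation}\label{red}
Pw=-R-\cN(w),\qquad P=-\nabla^\mu\nabla_\mu+V,
\end{equation}
where
\begin{align*}
(Vw)_\phi&=\frac\lambda2(|\Phi|^2-1)\psi+\lambda\Rr(\bar\Phi\psi)\Phi+i\Ii(\bar\Phi\psi)\Phi+2ia^\mu\nabla_\mu\Phi,\\
(Vw)_\nu&=|\Phi|^2a_\nu+2\Ii(\overline{\nabla_\nu\Phi}\,\psi),\\
\cN(w)_\phi&=2ia^\mu\nabla_\mu\psi+\big(\lambda\Rr(\bar\Phi\psi)+i\Ii(\bar\Phi\psi)\big)\psi+\Big(a^\mu a_\mu+\frac\lambda2|\psi|^2\Big)\phi,\\
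\cN(w)_\nu&=(|\phi|^2-|\Phi|^2)a_\nu-\Ii(\bar\psi\nabla_\nu\psi).
\end{align*}
All coefficients are bounded with all their derivatives, and $\cN$ is a sum of monomials of type $w\,\partial w$, $w^2$ and $w^3$. Therefore, for $s\ge2$ and on bounded sets,
\begin{equation}\label{lip}
\|\cN(w)-\cN(w')\|_{H^{s-1}}\le C(\|w\|_s+\|w'\|_s)\|w-w'\|_s.
\end{equation}
We shall also need the scalar operator
\[P^0=-\Box+|\Phi|^2.\]

\subsection{\underline{Step 2}: Estimates for the linearized operator}

\subsubsection{One vortex}\label{ss:one}

Let $P_k$ and $V_k$ be defined like $P$ and $V$, with $(\phi_k,A_k)$ in place of $(\Phi,\cA)$. In this paragraph $\nabla$ refers to $A_k$, and $(\tau,y)=(\tau_k,y_k)$. Expand $a=a_\tau d\tau+a_1'dy^1+a_2'dy^2$, and let $\langle\cdot,\cdot\rangle_k$ be the scalar product associated with
\[|w|_k^2=|\psi|^2+a_\tau^2+(a_1')^2+(a_2')^2.\]
The formulas defining $P_k$ are Lorentz covariant, and $\nabla_\tau\phi_k=0$. Hence $a_\tau$ decouples, $V_k$ is symmetric for $\langle\cdot,\cdot\rangle_k$, and
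\[P_k=\partial_\tau^2+L_k,\]
where $L_k$ is independent of $\tau$ and self-adjoint on $L^2(dy)$ with domain $H^2$. The two lemmas below are proved in the Appendix.

\begin{Lem}\label{lem:spec}
The essential spectrum of $L_k$ lies in $[\min(1,\lambda),\infty)$, and $L_k$ has exactly $m_k$ negative eigenvalues, counted with multiplicity. If $L_kY=-\kappa^2Y$ with $\kappa\ge0$ and $Y\in H^2$, then $|\partial^\beta Y|\le C_\beta e^{-(\kappa+c)|y|}$ for some $c>0$ and all $\beta$.
\end{Lem}

Let $(Y_j)_{j\in J_k}$ be orthonormal eigenfunctions for the negative eigenvalues $-\kappa_j^2$. The index sets $J_k$ are taken disjoint, with union $\{1,\dots,m\}$. Set
\[e_j=\kappa_j/\gamma_k,\qquad Z_j^\pm=e^{\pm\kappa_j\tau}Y_j(y).\]
Let $\mathcal Z_k$ be the finite set formed by the $Z_j^\pm$, $j\in J_k$, and by $Y$ and $\tau Y$ for $Y$ in a basis of $\ker L_k$. Its elements solve $P_kZ=0$. Denote by $Z^t$ the solution obtained from $Z$ on replacing $\tau$ by $\tau-t/\gamma_k$. By \eqref{frame} and Lemma \ref{lem:spec}, there is $c_1>0$ such that at time $r$,
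\begin{equation}\label{sizeZ}
|\partial^\beta Z^t(r,x)|\le C_\beta\,e^{-2c_1|y|}\times
\begin{cases}e^{\pm e_j(r-t)}&\text{if }Z=Z_j^\pm,\\ 1+|r-t|&\text{otherwise.}\end{cases}
\end{equation}

On the slices $\{t=\text{const}\}$ we define the Weinstein functional and the symplectic form
\begin{align*}
H_k(w)&=\int\Big(\sum_{\mu=0}^2|\nabla_\mu w|_k^2+\langle V_kw,w\rangle_k+2\langle\nabla_0w,v_k^i\nabla_iw\rangle_k\Big)dx,\\
\Omega_k(w,Z)&=\int\big(\langle\nabla_0w,Z\rangle_k-\langle w,\nabla_0Z\rangle_k\big)dx.
\end{align*}
The first is twice the flux of the energy current associated with $\partial_t+v_k\cdot\partial_x=\gamma_k^{-1}\partial_\tau$. The coefficients of $P_k$ do not depend on $\tau$, and $A_k$ has no $d\tau$ component. Thus, when $P_kZ=0$,
\begin{equation}\label{laws}
\frac d{dt}H_k(w)=2\int\langle P_kw,\nabla_0w+v_k^i\nabla_iw\rangle_k\,dx,\qquad
\frac d{dt}\Omega_k(w,Z)=\int\langle P_kw,Z\rangle_k\,dx.
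\end{equation}

\begin{Lem}\label{lem:coer}
We have $\Omega_k(Z_i^-,Z_j^+)=-2\kappa_j\delta_{ij}$ for $i,j\in J_k$. Moreover, at every time $t$,
\[H_k(w)\ge c\|w(t)\|_1^2-C\sum_{Z\in\mathcal Z_k}\Omega_k(w,Z^t)^2.\]
\end{Lem}

For scalar Klein--Gordon equations, statements of this kind are in \cite{CMu,CMa}. For $j\in J_k$, put
\[\alpha_j[w](t)=-\frac{e^{-e_jt}}{2\kappa_j}\,\Omega_k(w,Z_j^+).\]
Then $\alpha_j[Z_i^-]=\delta_{ij}e^{-e_jt}$, and by \eqref{sizeZ} and \eqref{laws},
\begin{equation}\label{ode1}
|\alpha_j|\le C\|w\|_1,\qquad |\alpha_j'+e_j\alpha_j|\le C\|e^{-c_1|y|}P_kw\|_{L^2}.
\end{equation}
Assume now that $\|w(t)\|_1=O(t^{-2})$. Then $H_k(w)$ tends to $0$ at infinity, and so does $\Omega_k(w,Z^t)$ for fixed $t$, unless $Z$ is one of the $Z_j^+$. Integrating \eqref{laws} from $t$ to $\infty$ and applying Lemma \ref{lem:coer}, we obtain
\begin{multline}\label{one}
\|w(t)\|_1^2\le C\int_t^\infty\|P_kw\|_{L^2}\|w\|_1\,dr\\
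+C\Big(\int_t^\infty(1+r-t)\|e^{-c_1|y|}P_kw\|_{L^2}\,dr\Big)^2+C\sum_{j\in J_k}\alpha_j(t)^2.
\end{multline}

\subsubsection{The localized functional}

Choose smooth functions $\tilde\eta_k$ on $\RR^2$, with compactly supported gradients, such that $\sum_k\tilde\eta_k^2=1$ and $\tilde\eta_k=1$ near $v_k$. Set $\eta_k(t,x)=\tilde\eta_k(x/t)$. For $t\ge T_0$ with $T_0$ large, we have $|y_l|\ge ct$ on the support of $\eta_k$ whenever $l\ne k$. On this support we can therefore define
\[g_k=\prod_{l\ne k}\frac{\phi_l}{|\phi_l|},\qquad U_k(\psi,a)=(\bar g_k\psi,a).\]
The map $U_k$ removes the long-range phase created by the other vortices. Indeed, if locally $\phi_l=|\phi_l|e^{i\vartheta_l}$, then $A_l-d\vartheta_l=-\Ii(\bar\phi_lD\phi_l)/|\phi_l|^2$. So by \eqref{decay}, on the support of $\eta_k$ and with all derivatives,
\begin{equation}\label{compare}
\bar g_k\Phi=\phi_k+O(e^{-3\theta t}),\qquad \cA+i\bar g_k\,dg_k=A_k+O(e^{-3\theta t}).
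\end{equation}
Consequently $U_kPU_k^{-1}-P_k$ is, on that set, a first order operator with coefficients $O(e^{-3\theta t})$. The commutator $[P_k,\eta_k]$ is also of first order; its coefficients are $O(1/t)$ and are supported where $|y_k|\ge ct$. The functions $w_k=\eta_kU_kw$ thus satisfy
\begin{equation}\label{local}
\begin{aligned}
\|P_kw_k\|_{L^2}&\le C\big(\|Pw\|_{L^2}+t^{-1}\|w\|_1\big),\\
\|e^{-c_1|y_k|}P_kw_k\|_{L^2}&\le C\big(\|Pw\|_{L^2}+e^{-3\theta t}\|w\|_1\big).
\end{aligned}
\end{equation}
Since $w=\sum_k\eta_kU_k^{-1}w_k$, the norms $\|w\|_1$ and $\sum_k\|w_k\|_1$ are equivalent. The localized functional is $\sum_kH_k(w_k)$, and it leads to our main estimate.

\begin{Prop}\label{prop:key}
There is $C_0$ with the following property. Let $T\ge T_0$, and let $w\in X^1(T)$ satisfy $\|w(t)\|_1=O(t^{-2})$ and $Pw\in L^1_{loc}L^2$. Set $\alpha_j=\alpha_j[w_k]$ for $j\in J_k$. Then for $t\ge T$,
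\begin{gather}
w^*(t)\le C_0\Big(\int_t^\infty\frac{w^*(r)}r\,dr+\int_t^\infty(1+r-t)\|Pw\|_{L^2}\,dr+\sup_{r\ge t}\sum_j|\alpha_j(r)|\Big),\label{key}\\
|\alpha_j|\le C\|w\|_1,\qquad|\alpha_j'+e_j\alpha_j|\le C\big(\|Pw\|_{L^2}+e^{-3\theta t}\|w\|_1\big).\label{ode}
\end{gather}
Estimate \eqref{key} also holds for scalar functions, with $P^0$ in place of $P$ and without the $\alpha_j$.
\end{Prop}

\begin{proof}
Estimate \eqref{ode} follows from \eqref{ode1} and \eqref{local}. Let $I$ be the quantity in parentheses in \eqref{key}. Apply \eqref{one} to each $w_k$ at a time $t'\ge t$, and use \eqref{local} together with $(1+r-t)e^{-3\theta r}\le C/r$. This gives $\|w(t')\|_1^2\le Cw^*(t)I+CI^2$, and \eqref{key} follows by taking the supremum in $t'$.

The operator $-\Box+|\phi_k|^2$ is the $a_\tau$ block of $P_k$. Since $-\Delta+|q_k|^2\ge0$, the $Y_j$ have no $a_\tau$ component. So \eqref{one} holds for this block without the $\alpha_j$, and the same localization, with $U_k$ replaced by the identity, applies to $P^0$.
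\end{proof}

We fix once and for all
\[M=\lceil4C_0\rceil+3,\qquad N=M+5.\]

\begin{Cor}\label{cor:scalar}
Let $T\ge T_0$.
\begin{enumerate}
\item[(i)] If $\chi\in X^1(T)$, $\|\chi(t)\|_1=O(t^{-M})$ and $\|P^0\chi\|_{L^2}\le Ce^{-\theta t}\|\chi\|_1$, then $\chi=0$.
\item[(ii)] There is a linear map $f\mapsto\chi\in X^1(T)$ such that $P^0\chi=f$ and
\[\sup_{t\ge T}t^{M+2}\|\chi\|_1\le C\sup_{t\ge T}t^{M+4}\|f\|_{L^2}.\]
\end{enumerate}
\end{Cor}

\begin{proof}
(i) By \eqref{key}, $\chi^*(t)\le2C_0\int_t^\infty r^{-1}\chi^*(r)\,dr$ for $t\ge T'$, if $T'$ is large. The finite number $B=\sup_{t\ge T'}t^M\chi^*(t)$ thus satisfies $B\le2C_0B/M$, so $B=0$. Gronwall's lemma gives $\chi=0$ on $[T,T']$.

(ii) Let $\chi_S$ be the solution of $P^0\chi_S=\mathbf 1_{t\le S}f$ which vanishes for $t\ge S$. Multiplying \eqref{key} by $t^{M+2}$ and absorbing the first term, we get the stated bound for $\chi_S$, uniformly in $S$. The same estimate with $M-1$ in place of $M$ shows that $\chi_S$ converges as $S\to\infty$.
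\end{proof}

\subsubsection{Modified energies}

Let $\delta_h$ denote a difference quotient of step $h$ in one space variable.

\begin{Lem}\label{lem:mod}
Let $s\ge1$ and $w\in X^s(T)$, with $\|w(t)\|_s\to0$ and $Pw\in L^1_{loc}H^{s-1}$. Then, uniformly in $h$,
\[\|\delta_hw(t)\|_s\le C_s\int_t^\infty\big(\|w\|_s+\|\delta_hPw\|_{H^{s-1}}\big)dr.\]
\end{Lem}

\begin{proof}
Because of the term $2i\cA^\mu\partial_\mu\psi$ in $P$, the derivative of the usual Sobolev energy contains a quadratic term of top order. We remove it by using
\[\mathcal G_s(z)=\sum_{|\beta|\le s-1}\int\Big(\sum_{\mu=0}^2|\nabla_\mu\partial_x^\beta z|^2+|\partial_x^\beta z|^2\Big)dx,\]
which is equivalent to $\|z\|_s^2$. With $\zeta=\partial_x^\beta z$, the derivative of the corresponding integral is
\[2\int\Big(\langle\nabla_0\zeta,-\nabla^\mu\nabla_\mu\zeta+\zeta\rangle+\sum_{i=1,2}\langle\nabla_i\zeta,[\nabla_0,\nabla_i]\zeta\rangle\Big)dx.\]
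The commutator $[\nabla_0,\nabla_i]$ is a bounded multiplier. Since the principal part of $P$ has constant coefficients, $-\nabla^\mu\nabla_\mu\zeta-\partial_x^\beta Pz$ is bounded in $L^2$ by $C\|z\|_{s-1}$. Hence
\[\Big|\frac d{dt}\mathcal G_s(z)\Big|\le C\,\mathcal G_s(z)^{1/2}\big(\|z\|_{s-1}+\|Pz\|_{H^{s-1}}\big).\]
Take $z=\delta_hw$. Then $\|z\|_{s-1}+\|Pz-\delta_hPw\|_{H^{s-1}}\le C\|w\|_s$, and $\|z(t)\|_s\to0$ for fixed $h$. It remains to integrate from $t$ to $\infty$.
\end{proof}

\subsection{\underline{Step 3}: Solving the linear equation from infinity}

\begin{Prop}\label{prop:inv}
Let $\sigma>0$ be different from all the $e_j$. For $T$ large, there is a linear map $f\mapsto w\in X^2(T)$ such that $Pw=f$ and
\[\sup_{t\ge T}e^{\sigma t}\|w\|_2\le C_\sigma\sup_{t\ge T}e^{\sigma t}\|f\|_{H^1}.\]
\end{Prop}

\begin{proof}
We first solve $P_kw=f$, assuming $\|f(t)\|_{L^2}\le e^{-\sigma t}$. Suppose that $f$ vanishes for large $t$. Take the solution which vanishes for large $t$, and add to it the combination of the $Z_j^-$ with $e_j>\sigma$ for which $\alpha_j(T)=0$ for these indices. For $e_j<\sigma$, the function $\alpha_j$ still vanishes for large $t$. Integrating \eqref{ode1} from $T$ in the first case and from $\infty$ in the second, we get $|\alpha_j(t)|\le Ce^{-\sigma t}$. The number $B=\sup e^{\sigma t}\|w\|_1$ is finite, and \eqref{one} gives $B^2\le CB+C$. So $B\le C$.

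For general $f$, apply this to $\mathbf 1_{t\le S}f$. The construction is unchanged if $\sigma$ is slightly decreased, and the estimate for this smaller rate shows that the solutions converge as $S\to\infty$. We obtain a linear right inverse $S_k$ of $P_k$ with $\|S_kf(t)\|_1\le Ce^{-\sigma t}$.

Now let $\tilde Sf=\sum_k\eta_kU_k^{-1}S_k(\eta_kU_kf)$. As for \eqref{local},
\[\sup_{t\ge T}e^{\sigma t}\|P\tilde Sf-f\|_{L^2}\le\frac CT\sup_{t\ge T}e^{\sigma t}\|f\|_{L^2}.\]
For $T$ large, a Neumann series gives a solution of $Pw=f$ with $\sup e^{\sigma t}\|w\|_1\le C\sup e^{\sigma t}\|f\|_{L^2}$. The bound on $\|w\|_2$ follows from Lemma \ref{lem:mod} with $s=1$, letting $h\to0$. The linear Cauchy theory then gives $w\in X^2(T)$.
\end{proof}

\subsection{\underline{Step 4}: Conclusion of the proof of Theorem \ref{th:ex}$'$}

Compose the right inverse of Proposition \ref{prop:inv}, for $\sigma=\theta$, with the map $w\mapsto-R-\cN(w)$. By \eqref{error} and \eqref{lip}, on the ball $\{\sup_{t\ge T}e^{\theta t}\|w\|_2\le1\}$ the resulting map has size and Lipschitz constant $O(e^{-\theta T})$. For $T$ large it has a fixed point $w_\emptyset$, which solves \eqref{red}. The theorem is then a consequence of the next statement.

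\begin{Prop}\label{prop:true}
Let $T\ge T_0$, and let $w\in X^2(T)$ solve \eqref{red} with $\|w(t)\|_2=O(e^{-\theta t})$. Then $w$ is smooth, $\|w(t)\|_s\le C_se^{-\theta t}$ on $[T,\infty)$ for all $s$, and $G=0$. In particular $(\Phi+\psi,\cA+a)$ solves \eqref{AH}.
\end{Prop}

\begin{proof}
Assume the bound for some $s\ge2$. By \eqref{error}, and by \eqref{lip} applied to $w$ and to its translate,
\[\|\delta_hPw\|_{H^{s-1}}\le Ce^{-\theta t}(1+\|\delta_hw\|_s).\]
Lemma \ref{lem:mod} and Gronwall's lemma give $\|\delta_hw(t)\|_s\le Ce^{-\theta t}$, uniformly in $h$. This is the bound for $s+1$, and $w\in X^{s+1}(T)$ by the linear Cauchy theory. Higher time derivatives are estimated through the equation.

In particular $G$ is smooth and $\|G(t)\|_1=O(e^{-\theta t})$. By \eqref{noether} and \eqref{red0},
\[\Box G=\partial^\nu E_\nu=\Ii(\bar\phi\,iG\phi)=|\phi|^2G,\qquad\text{that is,}\qquad P^0G=(|\Phi|^2-|\phi|^2)G.\]
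Since $|\Phi|^2-|\phi|^2=O(e^{-\theta t})$ in $L^\infty$, Corollary \ref{cor:scalar}(i) shows that $G=0$.
\end{proof}

\section{Conditional uniqueness and classification of multi-vortices}

This section is devoted to Theorem \ref{th:uni}$'$. Since $H^1(\RR^2)$ does not embed in $L^\infty$, we use the following consequence of the Strichartz estimates for the wave equation \cite{KT}, which control the $L^4L^\infty$ norm for data in $H^{s}\times H^{s-1}$, $s>3/4$. On $I_t=[t,t+1]$,
\begin{equation}\label{stri}
\|z\|_{L^1(I_t,L^\infty)}\le C\big(\|z(t)\|_1+\|\Box z\|_{L^1(I_t,H^{-1/8})}\big).
\end{equation}
We also use the embeddings
\begin{equation}\label{emb}
H^{7/8}\subset L^2\cap L^{16},\qquad L^{16}\cdot L^2\subset L^{16/9}\subset H^{-1/8}.
\end{equation}

\subsection{Change of gauge}

\begin{Prop}\label{prop:gauge}
A multi-vortex satisfying \eqref{class} is gauge equivalent, for large $t$, to a multi-vortex whose perturbation $w'$ solves \eqref{red} and satisfies $\|w'(t)\|_1=O(t^{-M})$.
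\end{Prop}

\begin{proof}
Set $\phi'=e^{i\chi}\phi$, $\psi'=\phi'-\Phi$ and $a'=a+d\chi$. The condition $\partial^\mu a'_\mu=\Ii(\bar\Phi\psi')$ reads
\[P^0\chi=\partial^\mu a_\mu+|\Phi|^2(\chi-\sin\chi)-\Ii(\bar\Phi e^{i\chi}\psi).\]
When $\|\chi\|_1\le t^{-M-2}$, the right-hand side is $O(t^{-M-5})$ in $L^2$, and so is its Lipschitz constant as a function of $\chi\in H^1$. By Corollary \ref{cor:scalar}(ii) and the contraction principle, there is a solution $\chi\in X^1(T)$ with $\|\chi\|_1\le t^{-M-2}$, for $T$ large.

The pair $(\phi',\cA+a')$ solves \eqref{AH} in the sense of distributions. Indeed, $F$ and $\Ii(\bar\phi D\phi)$ are unchanged, $D'\phi'=e^{i\chi}D\phi$, and the equation for $\phi$ may be tested against $e^{-i\chi}\zeta$ for $\zeta\in C^\infty_c$, since this function is in $H^1$ with compact support.

At this stage $a'$ is $O(t^{-M-2})$ only in $L^2$, and $\psi'$ is $O(t^{-M-2})$ in $L^2\cap L^{16}$. We have to recover one derivative. The quantity $B_\mu=e^{i\chi}D_\mu\phi-\nabla_\mu\Phi$ is $O(t^{-M-2})$ in $L^2$. From the definition of $D'$, and from the Maxwell equation combined with the gauge condition,
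\begin{align}
\nabla_\mu\psi'&=B_\mu+ia'_\mu\phi',\label{g1}\\
\Box a'_\nu&=\partial_\nu\Ii(\bar\Phi\psi')-\Ii\big(\bar\Phi B_\nu+\overline{\psi'}e^{i\chi}D_\nu\phi\big)+R_\nu.\label{g2}
\end{align}
By \eqref{emb}, these identities show that $(1-\Box)a'=O(t^{-M-2})$ in $H^{-1/8}$. A free Klein--Gordon wave which tends to $0$ in $L^2$ vanishes, by conservation of its $H^{-1}\times H^{-2}$ norm. So $a'$ is given by Duhamel's formula from $+\infty$, and $a'=O(t^{-M-1})$ in $H^{7/8}$. By \eqref{g1}, it follows that $\psi'\in X^1(T)$ and $\|\psi'\|_1=O(t^{-M-1})$.

The equation for $\phi'$ can now be expanded into the first component of \eqref{red}. With \eqref{emb}, it gives $\Box\psi'=O(t^{-M-1})$ in $H^{-1/8}$. By \eqref{stri}, $\|\psi'\|_{L^1(I_t,L^\infty)}=O(t^{-M-1})$. Returning to \eqref{g2}, we find $(1-\Box)a'=O(t^{-M-1})$ in $L^1(I_t,L^2)$. Duhamel's formula finally gives $a'\in X^1(T)$ and $\|a'\|_1=O(t^{-M})$.
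\end{proof}

\subsection{Estimates for decaying solutions of the reduced system}

\begin{Lem}\label{lem:nl}
Let $w,w'\in X^1(T)$ solve \eqref{red}, with $w^*(T),w'^*(T)\le1$, and let $z=w'-w$. Then
\begin{align*}
\|Pw\|_{L^1(I_t,L^2)}&\le C\big(w^*(t)^2+e^{-3\theta t}\big),\\
\|Pz\|_{L^1(I_t,L^2)}&\le C\big(w^*(t)+w'^*(t)+e^{-3\theta t}\big)z^*(t).
\end{align*}
\end{Lem}

\begin{proof}
By \eqref{red} and \eqref{emb}, $\|\Box w\|_{H^{-1/8}}\le C(\|w\|_1+e^{-3\theta t})$ and $\|\Box z\|_{H^{-1/8}}\le C\|z\|_1$. So \eqref{stri} gives
\[\|w\|_{L^1(I_t,L^\infty)}\le C(w^*(t)+e^{-3\theta t}),\qquad\|z\|_{L^1(I_t,L^\infty)}\le Cz^*(t).\]
This controls the terms $w\,\partial w$, $w\,\partial z$ and $z\,\partial w'$. For the terms without derivatives, use $H^1\subset L^4\cap L^6$.
\end{proof}

\begin{Prop}[From polynomial to exponential decay]\label{prop:exp}
If $w\in X^1(T)$ solves \eqref{red} and $\|w(t)\|_1=O(t^{-M})$, then $\|w(t)\|_1=O(e^{-\theta t})$.
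\end{Prop}

\begin{proof}
We may increase $T$, and assume in particular $T\ge M/\theta$. For $S>T$, let
\[\omega(t)=t^{-M}e^{-\theta\min(t,S)},\qquad B=\sup_{t\ge T}\frac{w^*(t)}{\omega(t)}<\infty.\]
We bound the three terms of \eqref{key}, with constants independent of $S$. First,
\[\int_t^\infty\frac{w^*(r)}r\,dr\le\frac BM\,\omega(t).\]
Next, Lemma \ref{lem:nl} gives $\|Pw\|_{L^1(I_r,L^2)}\le Cr^{-M}B\omega(r)+Ce^{-3\theta r}$. Summing over unit intervals,
\[\int_t^\infty(1+r-t)\|Pw\|_{L^2}\,dr\le C(T^{2-M}B+1)\,\omega(t).\]
Finally, $\omega(r)\le e^{2\theta(t-r)}\omega(t)$ for $T\le r\le t$, and $e_j\ge3\theta$. Integrating \eqref{ode} from $T$, we get
\[|\alpha_j(t)|\le(C_T+CT^{-M}B)\,\omega(t).\]
Since $\omega$ is decreasing, \eqref{key} yields $B\le(C_0/M+CT^{2-M})B+C_T$. For $T$ large, $B$ is therefore bounded independently of $S$. We conclude by letting $S\to\infty$.
\end{proof}

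For $j\in J_k$, define the approximate mode $\cY_j=\eta_kU_k^{-1}Z_j^-$. By \eqref{sizeZ} and \eqref{compare}, with the $\alpha_i$ of Proposition \ref{prop:key} computed for $w=\cY_j$,
\begin{equation}\label{modes}
\|\cY_j\|_2\le Ce^{-e_jt},\qquad
\|P\cY_j\|_{H^1}+|\alpha_i-\delta_{ij}e^{-e_jt}|\le Ce^{-(e_j+3\theta)t}.
\end{equation}
In particular, a non-trivial combination of the $\cY_j$ with $e_j=e$ is not $o(e^{-et})$ for the norm $\|\cdot\|_1$.

\begin{Prop}[Difference of two solutions]\label{prop:diff}
Let $w,w'\in X^1(T)$ solve \eqref{red}, with $\|w\|_1+\|w'\|_1=O(e^{-\theta t})$. Then either $w=w'$ for large $t$, or there are $e\in\{e_1,\dots,e_m\}$ and real numbers $p_j$, not all zero, such that
\[\Big\|w'-w-\sum_{e_j=e}p_j\cY_j\Big\|_1=o(e^{-et}).\]
\end{Prop}

\begin{proof}
Let $z=w'-w$, and suppose that $\|z\|_1=O(e^{-\sigma t})$ for some $\sigma\ge\theta$. By Lemma \ref{lem:nl}, $\|Pz\|_{L^1(I_t,L^2)}=O(e^{-(\sigma+\theta)t})$. Integrating \eqref{ode}, we find that the coefficients of $z$ satisfy
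\[\alpha_j(t)=p_je^{-e_jt}+O(te^{-(\sigma+\theta)t}),\]
with $p_j=0$ unless $\sigma\le e_j<\sigma+\theta$. Let $\tilde z=z-\sum_jp_j\cY_j$ and $\sigma'=\sigma+\theta/2$. By \eqref{modes} and \eqref{key},
\[\tilde z^*(t)\le C_0I(t)+Ce^{-\sigma't},\qquad\text{where } I(t)=\int_t^\infty\frac{\tilde z^*(r)}r\,dr.\]
This means that $-(t^{C_0}I)'\le Ct^{C_0-1}e^{-\sigma't}$. As $t^{C_0}I\to0$, we deduce that $I$, and hence $\tilde z^*$, is $O(e^{-\sigma't})$.

If $p_j\ne0$ for some $j$ with $e_j<\sigma'$, the second alternative holds, with $e$ the least such exponent. Otherwise $\|z\|_1=O(e^{-\sigma't})$, and we repeat the argument with $\sigma'$ in place of $\sigma$.

If this process never stops, $z$ decays faster than any exponential. On the other hand, the energy inequality on $I_t$ and Lemma \ref{lem:nl} give
\[z^*(t)\le Cz^*(t+1)+Ce^{-\theta t}z^*(t).\]
Hence $z^*(t)\le(2C)^nz^*(t+n)$ for large $t$ and all $n$, and so $z^*(t)=0$.
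\end{proof}

\subsection{End of the proof}

\subsubsection{Construction of the family}

Let $w$ solve \eqref{red} with $\|w\|_2=O(e^{-\theta t})$, let $e$ be one of the exponents, and let $\cY=\sum_{e_j=e}p_j\cY_j$. The function $w+\cY+z$ solves \eqref{red} if
\[Pz=-P\cY-\cN(w+\cY+z)+\cN(w).\]
Choose $\sigma\in(e,e+\theta)$ different from all the $e_j$. When $\|z\|_2\le e^{-\sigma t}$, by \eqref{lip} and \eqref{modes}, the right-hand side is $O(e^{-(e+\theta)t})$ in $H^1$ and has Lipschitz constant $O(e^{-\theta t})$ with respect to $z$. Proposition \ref{prop:inv} and the contraction principle give, for large $t$, a solution $z$ with $\|z\|_2\le e^{-\sigma t}$.

Let $\bar e_1<\dots<\bar e_n$ be the distinct values of the $e_j$, and split $p\in\RR^m$ accordingly into blocks $p^1,\dots,p^n$. Starting from $w_\emptyset$, the preceding step defines successive solutions of \eqref{red} with
\[w_{p^1,\dots,p^l}=w_{p^1,\dots,p^{l-1}}+\sum_{e_j=\bar e_l}p_j\cY_j+o(e^{-\bar e_lt}).\]
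Call $w_p$ the last one (it is $w_\emptyset$ if $m=0$). By Proposition \ref{prop:true}, $(\phi^p,A^p)=(\Phi,\cA)+w_p$ is a smooth solution of \eqref{AH} in the background gauge, and it satisfies \eqref{conv}. If $l$ is the first block in which $p$ and $p'$ differ, then
\begin{equation}\label{param}
w_{p'}-w_p=\sum_{e_j=\bar e_l}(p'_j-p_j)\cY_j+o(e^{-\bar e_lt}).
\end{equation}

\subsubsection{Every multi-vortex satisfying \eqref{class} belongs to the family}

By Propositions \ref{prop:gauge} and \ref{prop:exp}, after a change of gauge its perturbation $w$ solves \eqref{red} and $\|w\|_1=O(e^{-\theta t})$. We choose the blocks $p^l$ inductively, so that
\[\|w-w_{p^1,\dots,p^l}\|_1=o(e^{-\bar e_lt}).\]
This is possible. Indeed, by Proposition \ref{prop:diff} and the induction hypothesis, $w-w_{p^1,\dots,p^{l-1}}$ either vanishes for large $t$ or has a leading term of exponent at least $\bar e_l$. We take for $p^l$ the coefficients of this term if its exponent is $\bar e_l$, and $p^l=0$ otherwise. After $n$ steps, the second alternative of Proposition \ref{prop:diff} is excluded for $w-w_p$. So $w=w_p$ for large $t$.

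\subsubsection{The members of the family are not gauge equivalent}

Suppose that $\phi^{p'}=e^{i\chi}\phi^p$ and $A^{p'}=A^p+d\chi$ for large $t$. Then $\chi$ is smooth, and both $d\chi$ and $(e^{i\chi}-1)\phi^p$ are $O(e^{-\theta t})$ in $L^2\cap L^\infty$. Since $|\phi^p|\ge1/2$ outside $K$ discs of fixed radius, the same bound holds for $e^{i\chi}-1$. By connectedness it holds for $\chi$, once a multiple of $2\pi$ has been subtracted.

Both solutions are in the background gauge, so $\Box\chi=\Ii\big(\bar\Phi(e^{i\chi}-1)\phi^p\big)$. This can be written
\[P^0\chi=|\Phi|^2(\chi-\sin\chi)-\Ii\big(\bar\Phi(e^{i\chi}-1)(\phi^p-\Phi)\big).\]
The right-hand side is bounded in $L^2$ by $Ce^{-\theta t}\|\chi\|_{L^2}$. Corollary \ref{cor:scalar}(i) gives $\chi=0$, and then $p=p'$ by \eqref{param}. Theorem \ref{th:uni}$'$ is proved.

\section*{Appendix}

We omit the index $k$.

\subsection*{Proof of Lemma \ref{lem:spec}}

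Let $\lambda_0=\min(1,\lambda)$. By \eqref{decay} and the formula for $V$,
\begin{equation}\label{Vinf}\tag{A.1}
\langle Vw,w\rangle\ge(\lambda_0-Ce^{-c|y|})|w|^2.
\end{equation}
Thus $L+Ce^{-c|y|}\ge\lambda_0$, and Weyl's theorem gives the claim on the essential spectrum. For the same reason, and because it has no kernel, the nonnegative operator $-\Delta+|q|^2$ is invertible.

Let $\vec a=(a_1',a_2')$ and $G=\operatorname{div}\vec a-\Ii(\bar q\psi)$. By \eqref{red0}, the action of $L$ on $(\psi,\vec a)$ is that of the Hessian, plus $(-iGq,-\operatorname{grad}G)$. An integration by parts gives
\[\int\langle Lw,w\rangle\,dy=\mathcal E''(q,b)[\psi,\vec a]+\int\big(G^2+|\operatorname{grad}a_\tau|^2+|q|^2a_\tau^2\big)dy.\]
So the number of negative eigenvalues of $L$ is at most the Morse index. Conversely, take a subspace on which the Hessian is negative definite. Add to each of its elements the gauge direction $(i\chi q,\operatorname{grad}\chi)$, where $\chi=(-\Delta+|q|^2)^{-1}G\in H^2$. This linear operation makes $G$ vanish and does not change the value of the Hessian. It therefore produces a subspace of the same dimension on which $L$ is negative definite.

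Let $LY=-\kappa^2Y$, and set $\kappa'=(\kappa^2+\lambda_0/2)^{1/2}>\kappa$. Kato's inequality and \eqref{Vinf} give $\Delta|Y|\ge\kappa'^2|Y|$ outside a disc. Moreover $Y\to0$ at infinity, since $Y\in H^2$. By the maximum principle, $|Y|\le Ce^{-\kappa'|y|}$. Interior elliptic estimates give the same decay for the derivatives.

\subsection*{Proof of Lemma \ref{lem:coer}}

For solutions of $P_kw=0$, the quantities $H$ and $\Omega$ are fluxes of divergence-free currents. They can be computed on $\{\tau=0\}$ instead of $\{t=0\}$, provided the currents decay fast enough between these two planes. This gives
\begin{equation}\label{flux}\tag{A.2}
\begin{aligned}
\gamma H(w)&=\int_{\tau=0}\big(|\partial_\tau w|^2+\langle Lw,w\rangle\big)dy,\\
\Omega(w,Z)&=\int_{\tau=0}\big(\langle\partial_\tau w,Z\rangle-\langle w,\partial_\tau Z\rangle\big)dy.
\end{aligned}
\end{equation}
By \eqref{frame}, $|\tau|\le|v||y|$ between the two planes. The $Z_j^\pm$ decay exponentially there, by Lemma \ref{lem:spec}. So \eqref{flux} applies to them, and $\Omega(Z_i^-,Z_j^+)=-2\kappa_j\delta_{ij}$.

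We turn to the inequality. By translation along the trajectory of the vortex we may take $t=0$, and by density we may assume that the Cauchy data of $w$ are in $C^\infty_c$. Both sides depend only on these data, so we may replace $w$ by the corresponding solution of $P_kw=0$. It is supported in a set $\{|x|\le|t|+C\}$. As $|v|<1$, this set meets the region between the two planes in a compact set, and \eqref{flux} holds for $w$.

Let $\mathsf n^2=\|w|_{\tau=0}\|_{H^1}^2+\|\partial_\tau w|_{\tau=0}\|_{L^2}^2$. By \eqref{flux}, the scalar products of $w|_{\tau=0}$ with the $Y_j$ and with $\ker L$ are linear combinations of the $\Omega(w,Z)$, $Z\in\mathcal Z$. On the orthogonal complement of these eigenfunctions, $L$ is coercive in $H^1$, by Lemma \ref{lem:spec}. Hence
\[\mathsf n^2\le C_1H(w)+C_2\sum_{Z\in\mathcal Z}\Omega(w,Z)^2.\]
On the other hand, since $|v|<1$, the definition of $H$ and \eqref{Vinf} give, for some fixed radius $\varrho$,
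\[\|w(0)\|_1^2\le C_3H(w)+C_4\int_{t=0,\ |y|\le\varrho}|w|^2\,dx.\]
The last domain of integration lies in $\{|\tau|\le\varrho\}$. On this slab, the energy inequality in the rest frame gives $\|\partial_\tau w(\tau)\|_{L^2}\le C\mathsf n$. Integrating in $\tau$ from $0$, we see that the last integral is at most $C\mathsf n^2$. Combining the two displayed inequalities proves the lemma.

\begin{thebibliography}{99}
\small

\bibitem{BC} M.~S. Berger and Y.~Y. Chen, Symmetric vortices for the Ginzburg--Landau equations of superconductivity and the nonlinear desingularization phenomenon, \emph{J. Funct. Anal.} 82 (1989).

\bibitem{BM} J. Burzlaff and V. Moncrief, The global existence of time-dependent vortex solutions, \emph{J. Math. Phys.} 26 (1985).

\bibitem{CJ} G. Chen and J. Jendrej, Asymptotic stability and classification of multi-solitons for Klein--Gordon equations, \emph{Comm. Math. Phys.} 405 (2024).

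\bibitem{Co} V. Combet, Multi-soliton solutions for the supercritical gKdV equations, \emph{Comm. Partial Differential Equations} 36 (2011).

\bibitem{CF} R. C\^ote and X. Friederich, On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem{CMa} R. C\^ote and Y. Martel, Multi-travelling waves for the nonlinear Klein--Gordon equation, \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{CMu} R. C\^ote and C. Mu\~noz, Multi-solitons for nonlinear Klein--Gordon equations, \emph{Forum Math. Sigma} 2 (2014).

\bibitem{FB} Y. Four\`es-Bruhat, Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Acta Math.} 88 (1952).

\bibitem{Fr} X. Friederich, On existence and uniqueness of asymptotic $N$-soliton-like solutions of the nonlinear Klein--Gordon equation, \emph{Math. Z.} 302 (2022).

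\bibitem{GS1} S. Gustafson and I.~M. Sigal, The stability of magnetic vortices, \emph{Comm. Math. Phys.} 212 (2000).

\bibitem{GS2} S. Gustafson and I.~M. Sigal, Effective dynamics of magnetic vortices, \emph{Adv. Math.} 199 (2006).

\bibitem{tH} G. 't~Hooft, Renormalizable Lagrangians for massive Yang--Mills fields, \emph{Nuclear Phys. B} 35 (1971).

\bibitem{JT} A. Jaffe and C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, 1980.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).

\bibitem{LPPSS} J. L\"uhrmann, J.~M. Palacios, F. Pusateri, W. Schlag and S. Shahshahani, Asymptotic stability of the degree-one vortex in the abelian Yang--Mills--Higgs model, arXiv:2608.10610.

\bibitem{Man} N.~S. Manton, A remark on the scattering of BPS monopoles, \emph{Phys. Lett. B} 110 (1982).

\bibitem{Ma} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations, \emph{Amer. J. Math.} 127 (2005).

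\bibitem{MM} Y. Martel and F. Merle, Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation, arXiv:2609.09967.

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations, \emph{Duke Math. J.} 133 (2006).

\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{NO} H.~B. Nielsen and P. Olesen, Vortex-line models for dual strings, \emph{Nuclear Phys. B} 61 (1973).

\bibitem{Pl} B. Plohr, \emph{The existence, regularity, and behavior of isotropic solutions of classical gauge field theories}, Ph.D. thesis, Princeton University, 1980.

\bibitem{St} D. Stuart, Dynamics of abelian Higgs vortices in the near Bogomolny regime, \emph{Comm. Math. Phys.} 159 (1994).

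\bibitem{Ta} C.~H. Taubes, Arbitrary $N$-vortex solutions to the first order Ginzburg--Landau equations, \emph{Comm. Math. Phys.} 72 (1980).

\end{thebibliography}

\end{document}
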